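\documentclass{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,algorithm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\nnz}{nnz}

\title{Exact Arithmetic Lanczos Rates without Storing the Basis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lanczos method, conjugate gradients, finite precision, bit complexity, deflation}
\subjclass{65F10, 65F15, 65F50, 68Q25}

\begin{document}

\begin{abstract}
In exact arithmetic, the Lanczos method adapts to the entire spectrum of a symmetric matrix while storing only a few vectors. Rounding errors destroy this combination. The general remedies, reorthogonalization and extended precision, multiply the memory and the vector work by the number of iterations. We prove that this price can be avoided for every distribution of eigenvalues. Suppose that the eigenvalues of an $n\times n$ symmetric matrix of norm at most one are separated from each other and from zero by $1/\mathrm{poly}(n)$, and that $k$ exact Krylov iterations suffice to halve any residual. We solve linear systems to inverse polynomial accuracy using $k\,n^{o(1)}$ matrix-vector products, words of $n^{o(1)}$ bits, and $(n+k^2)\,n^{o(1)}$ bits of memory. The bit complexity is $(k\nnz(A)+k^3)\,n^{o(1)}$. The analogous result holds for extremal eigenvalues. Separation is unnecessary if $k$ is measured over tiny perturbations of the matrix. The algorithm needs no knowledge of the spectrum and never stores a Krylov basis of length $k$ or the eigenvectors that it deflates.
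\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal S^n$ denote the real symmetric $n\times n$ matrices, and let $A\in\mathcal S^n$ have norm at most one and eigenvalues $\lambda_1\ge\dots\ge\lambda_n$. The Lanczos method, together with its relatives CG and MINRES, searches the Krylov subspace
$$\mathcal K_m(A,b)=\{p(A)b : \deg p<m\}.$$
Its convergence in exact arithmetic is therefore governed by polynomials that are small on the spectrum. For linear systems, the relevant degree is
\begin{equation}\label{eq:k}
k(A)=\min\big\{\deg p : p(0)=1,\ |p(\lambda_l)|\le \tfrac12 \text{ for all } l\big\},
\end{equation}
and for computing $\lambda_1$ to accuracy $\epsilon$, it is
\begin{equation}\label{eq:keps}
k_\epsilon(A)=\min\big\{\deg p : p(\lambda_1)=1,\ |p(\lambda_l)|\le \tfrac12 \text{ whenever } \lambda_l\le\lambda_1-\epsilon\big\}.
\end{equation}

Error estimates for these methods are of two kinds. Uniform estimates replace the spectrum by an interval. They give $k_\epsilon(A)=O(\epsilon^{-1/2})$, and $k(A)=O(\sqrt\kappa)$ for positive definite $A$ with condition number $\kappa$. Distribution dependent estimates use the gaps in the spectrum and place zeros of $p$ on isolated eigenvalues. They can be smaller by an arbitrarily large factor, and they explain why the Lanczos method can far outperform Chebyshev iteration.

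The two kinds behave very differently under rounding. Uniform estimates survive with a logarithmic number of bits. A polynomial that exploits the distribution, on the other hand, may be exponentially large between the eigenvalues, and it amplifies each rounding error accordingly. There are two general ways to recover a convergence rate of $k$ iterations. One can store the basis and reorthogonalize, or one can use words whose length is proportional to $k$. Either way, the memory grows from $n$ to $nk$, and the vector work grows from $nk$ to $nk^2$.

\begin{example}\label{ex:out}
Let $A$ be positive definite, with $O(n)$ non-zero entries of $O(\ln n)$ bits each. Suppose that at most $\sqrt n$ eigenvalues lie anywhere in $[n^{-10},1]$ and that the others lie in $[n^{-11},n^{-10}]$. A Chebyshev polynomial for the lower interval, multiplied by one linear factor for each outlier, shows that $k(A)=O(\sqrt n)$. The uniform estimate is $O(n^{11/2})$. Up to logarithms, classical reorthogonalization and extended precision both need $n^{3/2}$ bits of memory and $n^2$ bit operations. The method of this paper needs $n^{1+o(1)}$ bits of memory and $n^{3/2+o(1)}$ bit operations.
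\end{example}

This paper asks whether, on every spectrum, a finite precision algorithm can have both the iteration count and the short memory of the exact method.

\subsection{Related Work}
Kuczy\'nski and Wo\'zniakowski \cite{KW} proved that $m$ iterations from a random start approximate $\lambda_1$ with expected error $O(\ln^2n/m^2)$. Urschel \cite{U} sharpened this estimate, proved nearly matching lower bounds, and gave better estimates for particular eigenvalue distributions. See also the lower bounds in \cite{SER}. Distribution dependent estimates go back to Kaniel, Paige, and Saad (see \cite{Saad}), and were developed for outliers in \cite{AL} and for general eigenvalue densities in \cite{BK}. All of these analyses assume exact arithmetic.

Greenbaum \cite{G} showed that finite precision CG matches any polynomial that is small on tiny \emph{intervals} around the eigenvalues. Musco, Musco, and Sidford \cite{MMS} proved that the uniform estimates hold in finite precision, extending work of Druskin and Knizhnerman. They also showed that Greenbaum's bound can be far from \eqref{eq:k}. For intervals of radius $\eta\le 1/(20\kappa^2)$, there are matrices with $O(\ln\kappa\,\ln(1/\eta))$ eigenvalues on which it requires degree $\Omega(\kappa^{1/5})$. They highlight as an open question whether the bound on the discrete spectrum carries over to finite precision.

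Selective orthogonalization \cite{PS} reduces the work of keeping converged directions deflated, and restarting or compression \cite{CKS} reduces the size of the basis. In these methods, each deflated direction still has to be represented by stored vectors of length $n$. Randomized preconditioners treat spectra of a prescribed shape, most often a cluster with large outliers \cite{DMY,DS}, and \cite{RR} gives deflation preconditioners that do not store a basis. The recursive method of \cite{BSLS} handles a few widely separated clusters in low precision. Recently, Kelner \cite{Kel} solved general polynomially conditioned systems in $\tilde O(n\nnz(A))$ bit operations. This matches the worst case $k=n$ of the exact method, but the bound does not improve when $k\ll n$.

\subsection{Contributions and Remainder of Paper}
Theorem \ref{thm:main} gives a solver for definite and indefinite systems whose number of products with $A$ is nearly $k(A)$. Theorem \ref{thm:eig} does the same for extremal eigenvalues and $k_\epsilon(A)$. The table compares the costs. It omits logarithmic factors, and in the last row a factor that is $n^{o(1)}$ for polynomial accuracy and separation.

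\begin{center}
\begin{tabular}{lcccc}
 & products & word length & memory & other work\\ \hline
exact arithmetic & $k$ & unbounded & $n$ reals & $nk$\\
reorthogonalization & $k$ & $1$ & $nk$ & $nk^2$\\
extended precision & $k$ & $k$ & $nk$ & $nk^2$\\
this paper & $k$ & $1$ & $n+k^2$ & $nk+k^3$
\end{tabular}
\end{center}

For $k\le\sqrt n$, every cost is thus that of the three-term recurrence, up to the omitted factor. We are not aware of an earlier algorithm that attains \eqref{eq:k} or \eqref{eq:keps} on general spectra with such memory and precision. The result answers the question of \cite{MMS} in its algorithmic form. It makes no claim about the unmodified recurrence.

The proof attaches to the spectrum a function $H(\sigma)$, which decreases from about $k$ as the scale $\sigma$ tends to zero. We show that the resolvent at scale $\sigma'$ is a polynomial of degree about $H(\sigma)/H(\sigma')$ in the resolvent at scale $\sigma$, up to a correction of rank about $H(\sigma)$. Along a chain of scales, the degrees telescope to $k$. The ranks fall at the same rate at which the resolvents become expensive, so every correction can be learned with about $k$ products. This balance is the main new idea.

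Several ingredients are borrowed. The corrections use the randomized range finder \cite{HMT} with a sparse embedding \cite{C}, kept in implicit form as in \cite{DMY,RR}. Chains of regularized problems appear in \cite{DS}. Thinning the zeros of a polynomial is a simple case of the discretization of logarithmic potentials (see \cite{BH}). The search for a shift in Section 4 follows \cite{GH}.

Section 2 fixes the model of computation and relates \eqref{eq:k} and \eqref{eq:keps} to exact convergence. Section 3 constructs the solver, and Section 4 treats extremal eigenvalues. Section 5 removes the separation hypothesis and lists what remains open.

\section{Preliminary Results}

Throughout, $L\ge\log_2 n$ is an integer and $\eta=2^{-L}$. Increasing $L$ only weakens the hypotheses of Theorems \ref{thm:main} and \ref{thm:eig}, so we assume that it exceeds a suitable absolute constant. All implied constants are absolute, $\|\cdot\|$ is the Euclidean or spectral norm, and $i=\sqrt{-1}$.

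We compute with complex fixed-point numbers of word length $W$. A \emph{product} is an evaluation of $Ax$, for a vector $x$ of such numbers, with error at most $2^{-W}$. If $A$ is given explicitly with $O(L)$-bit entries, a product costs $(\nnz(A)+n)W^{O(1)}$ bit operations. Memory counts everything except $A$ itself. Our overhead is a fixed power of
$$\Lambda=\Lambda(k,L)=L\exp\sqrt{\ln k\,\ln L}.$$
For every $\delta\in(0,1)$, we have $\Lambda^{O(1)}\le k^\delta L^{O(1/\delta)}$. If $k\le n$ and $L$ is polylogarithmic in $n$, then $\Lambda^{O(1)}=n^{o(1)}$.

The first proposition confirms that \eqref{eq:k} and \eqref{eq:keps} measure the behavior of the exact methods. For $b$ uniform on the sphere, its hypothesis holds with $w=n^{-5}$ with probability $1-O(1/n)$.

\begin{proposition}\label{prop:bench}
Let $b$ be a unit vector whose squared coordinates in an orthonormal eigenbasis of $A$ are at least $w>0$. In exact arithmetic, the following hold.
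\begin{enumerate}[(i)]
\item After $t\,k(A)$ steps, the MINRES residual is at most $2^{-t}$. If it is at most $\sqrt w/2$ after $m$ steps, then $k(A)\le m$.
\item After $t\,k_\epsilon(A)+1$ steps, the largest Ritz value has error at most $\epsilon+2\cdot4^{-t}/w$. If its error is at most $w\epsilon/4$ after $m$ steps, then $k_\epsilon(A)<m$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first claim in each part follows by taking the $t$th power of the optimal polynomial. The second claim in (i) follows by inspecting the residual polynomial. For the second claim in (ii), write the unit Ritz vector as $p(A)b$, where the zeros of $p$ are the other Ritz values. Its Rayleigh quotient gives $w\,p(\lambda_l)^2(\lambda_1-\lambda_l)\le w\epsilon/4$ for each $l$. If $T$ is the Lanczos matrix and $\theta$ its largest eigenvalue, then $1=\|p(T)e_1\|\le|p(\theta)|\le|p(\lambda_1)|$. Hence $p/p(\lambda_1)$ is admissible in \eqref{eq:keps}.
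\end{proof}

We represent resolvents by the unitary Cayley transforms
$$C_\sigma=(A+i\sigma I)(A-i\sigma I)^{-1}=I+2i\sigma(A-i\sigma I)^{-1}.$$
We call $(\sigma,\sigma')$ \emph{admissible} if $\eta^4\le\sigma'\le\sigma/2\le1$. For such a pair, direct substitution gives
\begin{equation}\label{eq:mob}
C_{\sigma'}=sI+(1-s^2)(C_\sigma+sI)^{-1},\qquad s=\frac{\sigma+\sigma'}{\sigma-\sigma'}\in[1+\eta^4,3].
\end{equation}

\begin{proposition}\label{prop:step}
Let $(\sigma,\sigma')$ be admissible, $\|M-C_\sigma\|\le\delta\le\eta^9$, and $B=M+sI$. Then $\|B\|\le5$ and $\|B^{-1}\|\le\eta^{-5}$. If $\|I-BX\|\le\eta^{28}$, then $M'=sI+(1-s^2)X$ satisfies
$$\|M'-C_{\sigma'}\|\le8\eta^{23}+2\delta\,\sigma/\sigma'.$$
\end{proposition}

\begin{proof}
Because $C_\sigma$ is unitary, $\|(C_\sigma+sI)^{-1}\|\le1/(s-1)$ and $\|B^{-1}\|\le2/(s-1)\le\eta^{-5}$. Therefore $\|X-B^{-1}\|\le\eta^{23}$ and $\|B^{-1}-(C_\sigma+sI)^{-1}\|\le2\delta/(s-1)^2$. Multiply by $s^2-1\le8$ and use $(s+1)/(s-1)=\sigma/\sigma'$.
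\end{proof}

\section{Linear Systems at the Exact Arithmetic Rate}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:main}
Let $A\in\mathcal S^n$ satisfy $\|A\|\le1$, and suppose that any two of the $n+1$ numbers $0,\lambda_1,\dots,\lambda_n$ differ by at least $2^{-L}$. Let $k(A)\le k\le n$. Given $k$ and $L$, a randomized algorithm constructs, with probability at least $1-2^{-L}$, a solver that maps every real unit vector $b$ to a vector $x$ with
$$\|x-A^{-1}b\|\le2^{-L}.$$
The construction and each solve use
\begin{enumerate}[(i)]
\item $k\Lambda^{O(1)}$ products with $A$, at word length $\Lambda^{O(1)}$,
\item $(n+k^2)\Lambda^{O(1)}$ bits of memory,
\item $k(n+k^2)\Lambda^{O(1)}$ further bit operations.
\end{enumerate}
\end{theorem}

\begin{proof}
The accuracy is established in Lemma \ref{lm:correct}, and the costs in Lemma \ref{lm:cost}.
\end{proof}

The hypotheses of the theorem are in force for the rest of the section. Our first task is to define the function $H$. It is used only in the analysis.

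\begin{lemma}\label{lm:H}
Let $h=400kL^2$. There is a polynomial $P$ such that $|P(\lambda_l)|\le\sqrt2$ for all $l$, and such that $H(\sigma)=\ln|P(i\sigma)|$ satisfies, for $0<\sigma\le2$,
\begin{enumerate}[(i)]
\item $100L\le H(\sigma)\le h$,
\item $H(\sigma)\le H(2\sigma)\le2H(\sigma)$,
\item $|P(z)|\le e^{11H(\sigma)}$ for all complex $|z|\le4\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We convert the optimal polynomial into a positive harmonic function and apply Harnack's inequality. Let $p$ be a real polynomial attaining \eqref{eq:k}, and let $f=(2p)^{150L}$. Then $|f(\lambda_l)|\le1$ and $f(0)\ge e^{100L}$. Factor $1+f(x)^2=|P(x)|^2$ on $\mathbb R$, with all zeros of $P$ in the open lower half-plane. Inspecting the linear factors of $P$ shows that
\begin{equation}\label{eq:mono}
|P(x+iy)|\le|P(x+iy')|\qquad\text{for real } x,y \text{ and } y'\ge|y|.
\end{equation}
Thus $U=\ln|P|$ is positive and harmonic in the upper half-plane, $H$ is increasing, and $H(\sigma)\ge U(0)\ge100L$.

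Lagrange interpolation at $0$ and at $k$ of the eigenvalues gives $|p|\le(k+1)(2/\eta)^k\le\eta^{-2k}$ on $[-1,1]$. Hence $U\le1+312kL^2$ there. The Bernstein--Walsh inequality gives
$$|P(2i)|\le(2+\sqrt5)^{\deg P}\max_{[-1,1]}|P|.$$
Since $\deg P\le150kL$, we obtain $H(2)\le h$, and (i) follows.

Harnack's inequality states that $U(z)\le e^{d(z,z')}U(z')$, where $d$ is the hyperbolic distance for the metric $|dz|/\operatorname{Im}z$. Since $d(i\sigma,2i\sigma)=\ln2$, we get (ii). For $|x|\le4\sigma$, we have $d(x+4i\sigma,i\sigma)\le1+\ln4$, and so $U(x+4i\sigma)\le4eH(\sigma)\le11H(\sigma)$. Together with \eqref{eq:mono}, this gives (iii).
\end{proof}

Next, we need an approximate $t$th root of a polynomial whose zeros lie on the unit circle.

\begin{proposition}\label{prop:thin}
Let $Q(u)=\prod_{a=1}^N(u-\omega_a)$, where the $\omega_a$ lie on the unit circle and are ordered by argument. Let $t$ divide $N$, and let $R(u)=\prod_{a=1}^{N/t}(u-\omega_{at})$. If $|v|\le3$ and $|v-\omega_a|\ge\gamma>0$ for all $a$, then
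$$\big|\ln|R(v)|-t^{-1}\ln|Q(v)|\big|\le2\ln(4/\gamma).$$
\end{proposition}

\begin{proof}
As $\omega$ travels once around the circle, $|v-\omega|$ has one increasing and one decreasing arc. The numbers $\ln|v-\omega_a|$ lie in $[\ln\gamma,\ln4]$, so their total variation is at most $2\ln(4/\gamma)$. In each block of $t$ consecutive indices, the last term differs from the block average by at most the variation within the block. Sum over the blocks.
\end{proof}

Call a matrix $B$ \emph{$(D,r)$-deflatable} if there is a polynomial $q(y)=\sum_{a=0}^Dq_ay^a$, with $q_0=1$ and $\sum_a|q_a|\le\eta^{-5D}$, such that $q(B)$ is within $\eta^{40}$ of a matrix of rank at most $r$. The next lemma contains the balance between degree and rank.

\begin{lemma}\label{lm:filter}
Let $(\sigma,\sigma')$ be admissible, and let $\|M-C_\sigma\|\le\eta^9$. Then $M+sI$ is $(D,r)$-deflatable whenever
$$3600L\,\frac{H(\sigma)}{H(\sigma')}\le D\le\eta^{-2}\qquad\text{and}\qquad r\ge18H(\sigma).$$
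\end{lemma}

\begin{proof}
We localize $P$ to the scale $\sigma$, move its zeros to the real line, and thin them. We then check that the resulting polynomial tolerates the perturbation of $C_\sigma$. Write $H=H(\sigma)$ and $H'=H(\sigma')$. Let $t=\lfloor H'/(100L)\rfloor\ge1$, and choose a multiple $N$ of $t$ in $[17H,18H]$.

\emph{Localization.} Let $P_N$ be the Taylor polynomial of $P$ at $0$ of degree $N$. By Lemma \ref{lm:H}(iii), the coefficient of $z^a$ in $P$ has modulus at most $e^{11H}(4\sigma)^{-a}$. Moreover, $e^{11H}2^{-N}\le1/8$. Hence $|P-P_N|\le1/8$ on $|z|\le2\sigma$. For real $x$ with $y=|x|/\sigma\ge2$,
$$|P_N(x)|\le e^{11H}\sum_{a=0}^N4^{-a}y^a\le e^{11H}y^N\sum_{a=0}^N4^{-a}2^{a-N}\le y^N.$$
It follows that
$$|P_N(\lambda_l)|\le2\,|1+i\lambda_l/\sigma|^N\ \text{ for all } l,\qquad |P_N(i\sigma')|\ge e^{H'}/2.$$

\emph{Real zeros.} Reflect each zero of $P_N$ in the upper half-plane across the real axis, and call the result $P_1$. This preserves the modulus on $\mathbb R$ and does not decrease it at $i\sigma'$. If $P_1$ has no non-real zero, set $P_2=P_1$. Otherwise, let $P_1^*(z)=\overline{P_1(\bar z)}$. Then $|P_1^*|<|P_1|$ in the open upper half-plane, and the reverse inequality holds in the open lower half-plane. Thus $P_2=P_1+\omega P_1^*$ has only real zeros for every $|\omega|=1$. Choose $\omega$ so that $|P_2(i\sigma')|\ge|P_1(i\sigma')|$. In both cases, $|P_2|\le2|P_N|$ on $\mathbb R$.

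Change to the variable $u=u(x)=(x+i\sigma)/(x-i\sigma)$. For real $\theta$, the functions $(x-\theta)/(x-i\sigma)$ and $1/(x-i\sigma)$ are constant multiples of $u-u(\theta)$ and $u-1$. Therefore $P_2(x)/(1+ix/\sigma)^N$ is a constant multiple of a monic polynomial $Q(u)$ of degree $N$, with all zeros on the unit circle. The points $u_l=u(\lambda_l)$ are the eigenvalues of $C_\sigma$, and $u(i\sigma')=-s$. At $x=i\sigma'$, the denominator has modulus $(1-\sigma'/\sigma)^N\le1$. Consequently,
\begin{equation}\label{eq:Q}
|Q(u_l)/Q(-s)|\le8e^{-H'}\le e^{-H'/2}\qquad\text{for all } l.
\end{equation}

\emph{Thinning.} Let $\gamma=\eta^6$. For $l\ne l'$,
$$|u_l-u_{l'}|=\frac{2\sigma|\lambda_l-\lambda_{l'}|}{|\lambda_l-i\sigma|\,|\lambda_{l'}-i\sigma|}\ge\frac{2\eta^5}{5}\ge2\gamma.$$
Call $l$ \emph{exceptional} if $u_l$ is at distance less than $\gamma$ from a zero of $Q$. Each zero accounts for at most one such index, so there are at most $N\le r$ of them. Let $R$ be as in Proposition \ref{prop:thin}. Since $t\ge H'/(200L)$, its degree satisfies $N/t\le3600LH/H'\le D$. Apply the proposition at $-s$ and at a non-exceptional $u_l$. Using \eqref{eq:Q} and $\ln(4/\gamma)\le5L$, we obtain
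\begin{equation}\label{eq:R}
\ln|R(u_l)/R(-s)|\le-\frac{H'}{2t}+20L\le-30L.
\end{equation}
Define
$$q(y)=\frac{R(y-s)}{R(-s)}=\prod_{a=1}^{N/t}\Big(1-\frac{y}{s+\omega_{at}}\Big).$$
Since $|s+\omega_{at}|\ge\eta^4$, the moduli of its coefficients sum to at most $(1+\eta^{-4})^D\le\eta^{-5D}$.

\emph{Perturbation.} On the circle $|z-u_l|=\gamma$, we have $\|(zI-C_\sigma)^{-1}\|\le1/\gamma$. Hence $\|(zI-\tilde M)^{-1}\|\le2/\gamma$ for every $\tilde M$ on the segment from $C_\sigma$ to $M$. The Riesz projection $E_l$ of $M$ for this circle therefore has rank one and norm at most $2$. Because $C_\sigma$ is normal, the associated eigenvalue $\tilde u_l$ satisfies $|\tilde u_l-u_l|\le\eta^9$. These $n$ eigenvalues exhaust the spectrum of $M$, so
$$q(M+sI)=\sum_{l=1}^n\frac{R(\tilde u_l)}{R(-s)}\,E_l.$$
The exceptional terms sum to a matrix of rank at most $r$. For the others, $|R(\tilde u_l)|\le(1+\eta^3)^D|R(u_l)|\le2|R(u_l)|$. By \eqref{eq:R}, their sum has norm at most $4ne^{-30L}\le\eta^{40}$.
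\end{proof}

Lemma \ref{lm:filter} is not constructive. To find a suitable polynomial and correction, we use two facts about random matrices. The first is Cohen's sparse embedding, rescaled to have integer entries.

\begin{proposition}[\cite{C}]\label{prop:ose}
Let $d\le n$ and $0<\delta<1/2$. There is an efficiently sampled random $n\times O(d\ln(d/\delta))$ matrix $S$, with $O(\ln(d/\delta))$ non-zero entries in each row, all equal to $\pm1$, that has the following property. For any fixed $d$-dimensional subspace of $\mathbb R^n$, with probability at least $1-\delta$, every $x$ in the subspace satisfies $\|S^Tx\|\ge\|x\|/2$.
\end{proposition}

By separating real and imaginary parts, the same conclusion holds for complex subspaces of dimension at most $d/2$, and for all complex subspaces if $d=n$.

\begin{proposition}\label{prop:test}
Let $\mathcal N$ be a complex linear space of $n\times n$ matrices, of dimension at most $D+1$, where $D\ge1$. Let $G$ be an $n\times cDL$ matrix of independent random signs, for a large enough constant $c$. With probability at least $1-\eta^4$, every $N\in\mathcal N$ satisfies $\|N\|_F\le4\|NG\|_F$.
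\end{proposition}

\begin{proof}
If $\|N\|_F=1$ and $g$ is a column of $G$, then $\mathbb E\|Ng\|^2=1$ and $\mathbb E\|Ng\|^4\le3$. By the Paley--Zygmund inequality, $\|Ng\|\ge1/2$ with probability at least $3/16$. The unit sphere of $\mathcal N$ has a $1/(4\sqrt n)$-net of size at most $(9\sqrt n)^{2D+2}$. Except with probability $(9\sqrt n)^{2D+2}(13/16)^{cDL}\le\eta^4$, each point of the net has such a column. Since $\|g\|=\sqrt n$, each point of the sphere then has a column with $\|Ng\|\ge1/4$.
\end{proof}

\begin{lemma}\label{lm:learn}
Let $1\le D,r\le\eta^{-2}$, $\|B\|\le5$, and $\|B^{-1}\|\le\eta^{-5}$. There is a randomized procedure $\textsc{Invert}(B,D,r)$ that either rejects or returns the data $(S,Z,q)$ of a matrix
\begin{equation}\label{eq:X}
X=\pi(B)+KZY^*q(B),\qquad K=[S,\,BS,\dots,B^DS],\quad Y=BK,\quad q(y)=1-y\pi(y).
\end{equation}
Here $S$ has $O(rL)$ columns and $O(L)$ entries $\pm1$ per row, and $\deg q\le D$. The entries of $Z$ and the coefficients of $q$ have $O(DL)$ bits. With probability at least $1-\eta^3$, both of the following hold.
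\begin{enumerate}[(i)]
\item If the procedure does not reject, then $\|I-BX\|\le\eta^{28}$.
\item If $B$ is $(D,r)$-deflatable, then the procedure does not reject.
\end{enumerate}
It applies $B$ and $B^*$ a total of $O(D^2L(r+D))$ times, to vectors of norm $\eta^{-O(D)}$ and with error $\eta^{cD}$ for a constant $c$. Apart from this, it uses $(n+r^2)(DL)^{O(1)}$ bits of memory and $(nr+r^3)(DL)^{O(1)}$ bit operations.
\end{lemma}

\begin{proof}
The procedure solves two regularized least squares problems. The first projects out a block Krylov space, and the second selects the polynomial.

Draw $S$ from Proposition \ref{prop:ose}, with $d=\min(2r,n)$ and $\delta=\eta^4$. Note that $\|S\|\le\|S\|_F\le\eta^{-1}$. Set
$$\tau=\eta^{5D+40},\qquad\Pi=Y(Y^*Y+\tau^2I)^{-1}Y^*.$$
The singular value decomposition of $Y$ shows that $\|I-\Pi\|\le1$ and $\|(I-\Pi)Y\|\le\tau/2$. Compute an approximation $Z$ to $(Y^*Y+\tau^2I)^{-1}$ with $\|\Pi-YZY^*\|\le\eta^{6D+35}$. For polynomials $q$ of degree at most $D$, define
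$$N(q)=(I-YZY^*)\,q(B).$$
If $q(0)=1$, then the matrix \eqref{eq:X} satisfies $I-BX=N(q)$ exactly.

Now draw $G$ as in Proposition \ref{prop:test}, and let
$$\Phi(q)=\|N(q)G\|_F^2+\tau^2\sum_{a=1}^D|q_a|^2.$$
Compute $\hat q$, with $\hat q(0)=1$, that minimizes $\Phi$ under this constraint to within $\eta^{60}$. Evaluate $\Phi(\hat q)$ to within $\eta^{60}$. Return $(S,Z,\hat q)$ if the computed value is at most $4\eta^{60}$, and reject otherwise.

The linear space of matrices $N(q)$ is fixed before $G$ is drawn. On the event of Proposition \ref{prop:test}, acceptance therefore implies $\|N(\hat q)\|\le4\sqrt5\,\eta^{30}\le\eta^{28}$. This proves (i).

For (ii), fix a polynomial $q$ witnessing deflatability. Write $F=q(B)=F_0+E$, with $\operatorname{rank}F_0\le r$ and $\|E\|\le\eta^{40}$. Let $V$ have orthonormal columns spanning the range of $F_0^*$. With probability at least $1-\eta^4$, the matrix $V^*S$ has a right inverse $\Omega$ of norm at most $2$. Then $F_0S\Omega V^*=F_0$, and so $F=FS\Omega V^*+E(I-S\Omega V^*)$. Since $F$ commutes with $B$,
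$$F=BFS\,\Omega V^*B^{-1}+BE(I-S\Omega V^*)B^{-1}.$$
The second term has norm at most $15\eta^{34}\le\eta^{33}$. The first equals $Y\Gamma$, where $\Gamma$ is the block column with blocks $q_a\Omega V^*B^{-1}$, so that $\|\Gamma\|\le2\eta^{-5D-5}$. Using $\|F\|\le\eta^{-6D}$, we find
$$\|N(q)\|\le\tfrac\tau2\|\Gamma\|+\eta^{33}+\eta^{6D+35}\|F\|\le\eta^{32}.$$
Since $\|G\|_F\le\eta^{-2}$, this gives $\Phi(q)\le2\eta^{60}$, and the procedure accepts.

It remains to count the work. The matrices $K$ and $Y$ are never stored. Each of $K$, $Y$, and their adjoints can be applied to a vector with $O(D)$ applications of $B$ or $B^*$, by Horner's rule or by successive powers. We form $Y^*Y$ one column at a time, using $O(D^2rL)$ applications. For each of the $O(DL)$ columns $g$ of $G$, we form the $D+1$ vectors $N(y^a)g$ and accumulate their inner products. This gives the quadratic form $\Phi$ with $O(D^3L)$ applications.

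Each of the two problems requires the inverse of a Hermitian matrix, of order $O(DrL)$, with eigenvalues in $[\tau^2,\eta^{-O(D)}]$. After scaling, the matrix is $I-T$ with $\|T\|\le1-\eta^{O(D)}$. The first $O(DL)$ factors of $(I-T)^{-1}=\prod_{a\ge0}(I+T^{2^a})$ give the required accuracy. All norms and all error amplification factors in these computations are $\eta^{-O(D)}$, so words of $O(DL)$ bits suffice.
\end{proof}

We can now assemble the solver. It lowers $\sigma'$ by one factor of two at a time. It keeps working from the same base operator until \textsc{Invert} rejects, and only then adds a level of recursion. The parameters are
$$J=\max\Big\{1,\Big\lceil\sqrt{\ln k/\ln L}\,\Big\rceil\Big\},\qquad\rho=\lceil h^{1/J}\rceil,\qquad D=7200L\rho,\qquad r_j=\lceil18h\rho^{-j}\rceil.$$
Since $k\le n\le2^L$, we have $J\le L$ and $D,r_j\le\eta^{-2}$. The initial operator is the truncated Neumann series
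$$M_0=I-2\sum_{a=0}^{23L}(-iA/2)^a,\qquad\text{which satisfies}\qquad\|M_0-C_2\|\le\eta^{22}/2.$$

\begin{algorithm}[ht]
\caption{Construction of the solver}\label{alg:main}
\begin{enumerate}
\item[1.] Set $j=0$, $\sigma_0=2$, and $\sigma'=1$.
\item[2.] While $\sigma'\ge\eta^4$:
\begin{enumerate}
\item[(a)] Set $s=(\sigma_j+\sigma')/(\sigma_j-\sigma')$, and run $\textsc{Invert}(M_j+sI,D,r_j)$.
\item[(b)] If it returns $X$, set $M'=sI+(1-s^2)X$, and halve $\sigma'$.
\item[(c)] If it rejects, and either $2\sigma'=\sigma_j$ or $j+1=J$, abort.
\item[(d)] If it rejects otherwise, set $M_{j+1}=M'$ and $\sigma_{j+1}=2\sigma'$, and increase $j$ by one.
\end{enumerate}
\item[3.] Output the map $b\mapsto\operatorname{Re}\big[(M'b-b)/(2i\eta^4)\big]$.
\end{enumerate}
\end{algorithm}

We say that $M_0$ has \emph{level} $0$, and that an operator built from $M_j$ in step (b) has level $j+1$. Each operator is a definite matrix, specified by its stored data and never formed. This point is essential. The matrix $M_j$ agrees with $C_{\sigma_j}$ to only $O(L)$ bits, but it can be applied to any number of bits with the same number of products. Extra precision therefore costs nothing in the recursion for the product count.

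\begin{lemma}\label{lm:correct}
With probability at least $1-\eta$, Algorithm \ref{alg:main} does not abort, and its output is a matrix within $2\eta^2$ of $A^{-1}$.
\end{lemma}

\begin{proof}
There are at most $4L+1+J\le6L$ calls to \textsc{Invert}, each with fresh randomness. We may assume that the conclusions of Lemma \ref{lm:learn} hold in every call whose input meets its hypotheses, at a total cost of $6L\eta^3\le\eta$ in probability. We prove two invariants by induction.

First, an operator of level $j$ built for the shift $\sigma$ is within $3^j\eta^{22}/\sigma$ of $C_\sigma$. This holds for $M_0$. Since $j\le J\le L$ and $\sigma\ge\eta^4$, the bound is always at most $\eta^{16}$, so Proposition \ref{prop:step} and Lemmas \ref{lm:filter} and \ref{lm:learn} apply. The error at the next level is at most
$$8\eta^{23}+2\cdot3^j\eta^{22}/\sigma'\le3^{j+1}\eta^{22}/\sigma'.$$

Second, $H(\sigma_j)\le h\rho^{-j}$. This holds for $j=0$ by Lemma \ref{lm:H}, and it implies $r_j\ge18H(\sigma_j)$. Suppose that \textsc{Invert} rejects at $\sigma'$. Then $M_j+sI$ is not $(D,r_j)$-deflatable, so Lemma \ref{lm:filter} forces $H(\sigma_j)/H(\sigma')>2\rho$. By Lemma \ref{lm:H},
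$$100L\le H(2\sigma')\le2H(\sigma')<H(\sigma_j)/\rho\le h\rho^{-j-1}.$$
In particular, $2\sigma'\ne\sigma_j$. Also $\rho^{j+1}<h\le\rho^J$, so $j+1<J$. The algorithm therefore does not abort. The current $M'$ was built from $M_j$ for the shift $2\sigma'$, and step (d) preserves both invariants.

At the end, $\|M'-C_\sigma\|\le\eta^{16}$ with $\sigma=\eta^4$. Thus $(M'-I)/(2i\sigma)$ is within $\eta^{12}$ of $(A-i\sigma I)^{-1}$, which is within $\sigma/\eta^2=\eta^2$ of $A^{-1}$. Taking the real part does not increase the error.
\end{proof}

\begin{lemma}\label{lm:cost}
On the event of Lemma \ref{lm:correct}, running Algorithm \ref{alg:main} and applying its output to within $\eta^2$ meet the bounds (i)--(iii) of Theorem \ref{thm:main}.
\end{lemma}

\begin{proof}
We treat the precision first. By \eqref{eq:X}, applying an operator of level $j+1$, or its adjoint, takes at most $5D$ applications of $M_j$ or $M_j^*$. It also takes $O(D)$ multiplications by $S$, $S^T$, or scalars, and one multiplication by $Z$ or $Z^*$.

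Along any path through this computation, the powers of $B$ contribute a factor $5^{O(D)}$. The matrices $S$ and $Z$ and the polynomial coefficients occur a bounded number of times, and each has norm $\eta^{-O(D)}$. Hence every intermediate vector, and the effect of every intermediate error on the output, is amplified by at most $\eta^{-O(D)}$. To process an input of norm $2^w$ with error $2^{-w}$, it is therefore enough to replace $w$ by $w+O(DL)$ at the level below. These increments add. Since the outermost requests have $w=O(DL)$, the word length is
$$W=O(JDL).$$

Next, we count products. An operator of level $j$ takes at most $T_j=O(L)(5D)^j\le L^{O(J)}\rho^j$ products. For $j<J$, we have $\rho^j<h$ by the proof of Lemma \ref{lm:correct}, and so $r_j\rho^j\le19h$. A call to \textsc{Invert} at level $j$ thus takes
$$O\big(D^2L(r_j+D)\big)\,T_j\le D^3L^{O(J)}h$$
products, and there are $O(L)$ calls. The final operator takes at most $L^{O(J)}\rho^J\le L^{O(J)}h$ products. Now $\rho\le2h^{1/J}=O(k^{1/J}L^2)$. By the choice of $J$, both $k^{1/J}$ and $L^J$ are at most $\Lambda$. This proves (i).

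At any time, we store the data $(S,Z,q)$ of at most $J+1$ operators, a bounded number of work vectors per level, and the workspace of one call to \textsc{Invert}. Since $r_j=O(kL^2)$, this proves (ii).

Finally, apart from its recursive calls, an application at any level costs $(n+k^2)\Lambda^{O(1)}$ bit operations. Charge this cost to one of the products that it triggers. Each product is charged at most $J+1$ times. Adding the $O(L)$ setup costs from Lemma \ref{lm:learn} proves (iii).
\end{proof}

The value of $k$ need not be known. The first invariant in Lemma \ref{lm:correct} does not use $k\ge k(A)$, so a run that finishes is accurate with high probability. The test in step (c) also keeps every run within the cost bounds for its own value of $k$. One may therefore try $k=1,2,4,\dots$, capped at $n$, until a run does not abort.

\section{Estimates for Extremal Eigenvalues}

We turn to the problem studied in \cite{KW,U}. The smallest eigenvalue is covered by replacing $A$ with $-A$.

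\begin{theorem}\label{thm:eig}
Let $A\in\mathcal S^n$ satisfy $\|A\|\le1$, and suppose that any two of $\lambda_1,\dots,\lambda_n$ differ by at least $2^{-L}$. Let $2^{-L}\le\epsilon\le1$, and let $\max\{1,k_\epsilon(A)\}\le k\le n$. With probability at least $1-2^{-L}$, a randomized algorithm returns a real vector $y$ such that
$$\lambda_1-\frac{y^TAy}{y^Ty}\le\epsilon,$$
within the bounds (i)--(iii) of Theorem \ref{thm:main}.
\end{theorem}

\begin{proof}
We show that every shift at least $\epsilon$ above $\lambda_1$ gives a linear system of degree $O(kL)$. We then approach $\lambda_1$ by inverse iteration.

Write a polynomial attaining \eqref{eq:keps} as $p=\prod_a(1-\xi_aw)$, in the variable $w=\lambda_1-x$. For $w\ge\epsilon$, we have $|1-\xi_aw|=w\,|1/w-\xi_a|$ and $1/w\in[0,1/\epsilon]$. Replacing each $\xi_a$ by the nearest point of $[0,1/\epsilon]$ does not increase this quantity, so we may assume that $\xi_a\in[0,1/\epsilon]$. Then $0\le p\le1$ for $0\le w\le\epsilon$, and $p\ge1$ for $w\le0$. The polynomial
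$$p^{L+1}\,(1-w/\epsilon)$$
is consequently at most $1$ in modulus at every eigenvalue, and at least $2$ at every $x\ge\lambda_1+\epsilon$. For $\lambda_1+\epsilon\le\mu\le2$, it follows that
$$k\big((\mu I-A)/4\big)\le\min\{n,\ k(L+1)+1\}.$$
Theorem \ref{thm:main} thus applies to $(\mu I-A)/4$ with $12L$ in place of $L$. Its overhead is still $\Lambda^{O(1)}$.

Draw $g$ with independent entries, uniform on the multiples of $\eta^4$ in $[-1,1]$. A unit eigenvector $v$ for $\lambda_1$ has a coordinate of modulus at least $n^{-1/2}$. Conditioning on the other coordinates of $g$ shows that $|v^Tg|\ge\eta^4$ with probability at least $1-\eta^3$.

Given $\mu$, let $d=\mu-\lambda_1\in[\epsilon,3]$ and $R=d(\mu I-A)^{-1}$. The matrix $R$ has norm one and fixes $v$. It contracts by at least $8/9$ on the eigenvectors with eigenvalue at most $\lambda_1-d/8$. The Rayleigh quotient of $R^{40L}g$ therefore has error at most
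$$d/8+2n\eta^{-8}(8/9)^{80L}\le3d/16.$$
We compute a multiple of this vector by $40L$ solves, rescaling between them. Each solve contributes an error of $O(\eta^{12})$ relative to its input, in the normalization of $R$. Since $\|R^{40L}g\|\ge\eta^4$ and $\|g\|\le\sqrt n$, the final relative error is at most $\eta^4$. Let $y$ be the computed vector, and let $\theta$ be a lower estimate of its Rayleigh quotient, accurate to $\eta^4$. Then
$$\lambda_1-d/4\le\theta\le\frac{y^TAy}{y^Ty}\le\lambda_1.$$

Start with $\mu=2$. If $\mu-\theta\le4\epsilon$, then $d\le4\epsilon$, and we return $y$. Otherwise $5d/4>4\epsilon$, and we replace $\mu$ by $(\mu+\theta)/2$. The new distance to $\lambda_1$ lies in $[3d/8,d/2]$, and so it is still at least $\epsilon$. The process stops after at most $L+2$ shifts. A union bound over $g$ and the solvers finishes the proof.
\end{proof}

By Proposition \ref{prop:bench}, whenever $m$ exact Lanczos iterations from a typical random start reach accuracy $\epsilon/(4n^5)$, Theorem \ref{thm:eig} reaches accuracy $\epsilon$ with $m\,\Lambda(m,L)^{O(1)}$ products.

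\section{Repeated and Clustered Eigenvalues}

The exact method treats a repeated eigenvalue as a single point, an advantage that an arbitrarily small perturbation removes. For a general matrix, the natural benchmark is therefore the exact method applied to nearby matrices. We obtain this benchmark from Minami's estimate.

\begin{proposition}[\cite{Min,CGK}]\label{prop:min}
Let $A\in\mathcal S^n$, and let $E$ be diagonal, with independent entries whose densities are bounded by $\beta$. The probability that $A+E$ has at least two eigenvalues in a given interval of length $\ell$ is $O\big((\beta n\ell)^2\big)$.
\end{proposition}

\begin{corollary}\label{cor:all}
Let $A\in\mathcal S^n$ satisfy $\|A\|\le1$, let $1\le k\le n$, and let $\mathcal E$ be the set of real diagonal matrices of norm at most $2^{-4L}$. No separation of the eigenvalues is assumed.
\begin{enumerate}[(i)]
\item If $\|A^{-1}\|\le2^L$ and $k(A+E)\le k$ for all $E\in\mathcal E$, then the conclusion of Theorem \ref{thm:main} holds.
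\item If $2^{-L}\le\epsilon\le1$ and $k_\epsilon(A+E)\le k$ for all $E\in\mathcal E$, then the conclusion of Theorem \ref{thm:eig} holds, with error $2\epsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take the diagonal entries of $E$ independent and uniform on $[-\eta^4,\eta^4]$. Cover $[-2,2]$ by $O(\eta^{-13})$ intervals of length $2\eta^{13}$, so that any two points within $\eta^{13}$ of each other share an interval. By Proposition \ref{prop:min}, all eigenvalue gaps of $A+E$ exceed $\eta^{13}$, except with probability $O(n^2\eta^{13-8})\le\eta^2$.

Round the entries of $E$ toward zero, to multiples of $\eta^{14}$. The rounded matrix lies in $\mathcal E$, can be sampled with $O(nL)$ random bits, and leaves gaps of at least $\eta^{13}/2$. Apply the relevant theorem to $(A+E)/2$, with $14L$ in place of $L$, and with $\epsilon/2$ in place of $\epsilon$ in case (ii). In case (i), $\|(A+E)^{-1}-A^{-1}\|\le2\eta^2$. In case (ii), the perturbation changes $\lambda_1$ and every Rayleigh quotient by at most $\eta^4$.
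\end{proof}

Estimates that depend only on intervals containing the bulk of the spectrum, and on the number and approximate location of the outliers, are insensitive to such perturbations. In Example \ref{ex:out}, for instance, $A+E$ has at most $\sqrt n$ eigenvalues above $2n^{-10}$, and the rest lie in $[n^{-11}/2,2n^{-10}]$. Corollary \ref{cor:all}, with $k=O(\sqrt n)$ and $L=O(\ln n)$, gives the costs claimed there.

The results here are asymptotic. We have not optimized the constants or tested the algorithm numerically. The algorithm matches the convergence rate of the Lanczos method but does not reproduce its iterates, and we have not treated general matrix functions. We also do not know whether $\Lambda^{O(1)}$ can be replaced by a power of $L$, or whether the $k^3$ term can be removed. Removing it would give bit complexity close to $k\nnz(A)$ for every $k$, joining Theorem \ref{thm:main} to the case $k=n$ settled in \cite{Kel}.

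{\small
\begin{thebibliography}{99}

\bibitem{AL} O. Axelsson and G. Lindskog. On the rate of convergence of the preconditioned conjugate gradient method. \emph{Numer. Math.} 48 (1986).

\bibitem{RR} O. Balabanov, C. Ju, K. He, A. Jeendgar, and M. W. Mahoney. Preconditioning via randomized range deflation (RandRAND). arXiv:2509.19747.

\bibitem{BH} B. Beckermann and T. Helart. On the sharpness of the weighted Bernstein--Walsh inequality, with applications to the superlinear convergence of conjugate gradients. arXiv:1707.07871.

\bibitem{BK} B. Beckermann and A. B. J. Kuijlaars. Superlinear convergence of conjugate gradients. \emph{SIAM J. Numer. Anal.} 39 (2001).

\bibitem{CKS} A. A. Casulli, D. Kressner, and N. Shao. Lanczos with compression for symmetric eigenvalue problems. arXiv:2602.20948.

\bibitem{C} M. B. Cohen. Nearly tight oblivious subspace embeddings by trace inequalities. \emph{SODA}, 2016.

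\bibitem{CGK} J.-M. Combes, F. Germinet, and A. Klein. Generalized eigenvalue-counting estimates for the Anderson model. \emph{J. Stat. Phys.} 135 (2009).

\bibitem{DMY} M. Derezi\'nski, C. Musco, and J. Yang. Faster linear systems and matrix norm approximation via multi-level sketched preconditioning. arXiv:2405.05865.

\bibitem{DS} M. Derezi\'nski and A. Sidford. Approaching optimality for solving dense linear systems with low-rank structure. arXiv:2507.11724.

\bibitem{GH} D. Garber, E. Hazan, C. Jin, S. M. Kakade, C. Musco, P. Netrapalli, and A. Sidford. Faster eigenvector computation via shift-and-invert preconditioning. \emph{ICML}, 2016.

\bibitem{G} A. Greenbaum. Behavior of slightly perturbed Lanczos and conjugate-gradient recurrences. \emph{Linear Algebra Appl.} 113 (1989).

\bibitem{HMT} N. Halko, P.-G. Martinsson, and J. A. Tropp. Finding structure with randomness. \emph{SIAM Rev.} 53 (2011).

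\bibitem{Kel} J. A. Kelner. Solving linear systems in $\widetilde O(mn\log\frac{\kappa}{\epsilon})$ bit operations. arXiv:2609.38101.

\bibitem{BSLS} J. Kelner, A. Marsden, V. Sharan, A. Sidford, G. Valiant, and H. Yuan. Big-step-little-step: efficient gradient methods for objectives with multiple scales. \emph{COLT}, 2022.

\bibitem{KW} J. Kuczy\'nski and H. Wo\'zniakowski. Estimating the largest eigenvalue by the power and Lanczos algorithms with a random start. \emph{SIAM J. Matrix Anal. Appl.} 13 (1992).

\bibitem{Min} N. Minami. Local fluctuation of the spectrum of a multidimensional Anderson tight binding model. \emph{Comm. Math. Phys.} 177 (1996).

\bibitem{MMS} C. Musco, C. Musco, and A. Sidford. Stability of the Lanczos method for matrix function approximation. \emph{SODA}, 2018. arXiv:1708.07788.

\bibitem{PS} B. N. Parlett and D. S. Scott. The Lanczos algorithm with selective orthogonalization. \emph{Math. Comp.} 33 (1979).

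\bibitem{Saad} Y. Saad. \emph{Numerical Methods for Large Eigenvalue Problems}. Revised edition, SIAM, 2011.

\bibitem{SER} M. Simchowitz, A. El Alaoui, and B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. \emph{STOC}, 2018.

\bibitem{U} J. C. Urschel. Uniform error estimates for the Lanczos method. \emph{SIAM J. Matrix Anal. Appl.} 42 (2021). arXiv:2003.09362.

\end{thebibliography}}

\end{document}
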